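# Nonlinear inviscid damping and vorticity depletion for the Poiseuille flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the plane Poiseuille flow on $\mathbb T\times\mathbb R$ is asymptotically stable for the two-dimensional Euler equations under small analytic perturbations, without symmetry assumptions. The velocity converges to a nearby shear flow at the rates of the linear theory. The vorticity scatters and is depleted at the critical streamline.

## 1. Introduction

Bedrossian and Masmoudi [BM] proved nonlinear inviscid damping for the Couette flow. Ionescu–Jia [IJ] and Masmoudi–Zhao [MZ] extended it to stable monotone shears. Chen–Wei–Zhang–Zhang [CWZZ] and Zhao [Z] treated variable density, and He–Iyer–Zhao [HIZ] treated vorticity vanishing to infinite order at a wall. All these theorems require a strictly monotone profile.

At a critical point of the profile, mixing degenerates. Bouchet and Morita [BoM] predicted that vorticity is expelled from the critical streamline and that this restores the damping rates. For the *linearized* equation this was proved by Wei–Zhang–Zhao [WZZ], Ionescu–Iyer–Jia [IIJ] and, with optimal pointwise rates, Beekie–Chen–Jia [BCJ]. Nonlinear results near the Poiseuille flow concern travelling waves [CEW2, CL], or viscous fluids with perturbations that shrink with the viscosity [CEW1, Zh]. In October 2026, [HIZ] recorded that "the nonlinear inviscid damping and vorticity depletion for non-monotone shears remain open."

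We solve this problem for the Poiseuille flow. Consider the constant-density Euler equations on $\mathbb T\times\mathbb R$ with $x$-periodic pressure. Write $\omega=\partial_yu^x-\partial_xu^y$. Let $f_k$ denote Fourier coefficients in $x$, and put $f_{\ne}=f-f_0$ and $T=1+t$.

**Theorem.** Let $R_0>0$ and $0<\delta\le10^{-3}$. There are $\varepsilon_0,C>0$ with the following property. Let $\psi_{\rm in}$ be real and extend holomorphically to
$$\{|\operatorname{Im}x|<R_0,\ |\operatorname{Im}y|<R_0\langle\operatorname{Re}y\rangle\},$$
with $|\psi_{\rm in}|\le\varepsilon\langle\operatorname{Re}y\rangle^{-1}$ and $\varepsilon\le\varepsilon_0$. Then the Euler equations with
$$u(0)=(y^2/2+\partial_y\psi_{\rm in},\,-\partial_x\psi_{\rm in})$$
have a global classical solution. There is a profile $U_\infty\in C^2$, with $|U_\infty''-1|\le C\varepsilon$ and a unique critical point $y_*$, such that the following hold.

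1. **Damping.**
$$\|u^y(t)\|_{L^2}\le C\varepsilon T^{-2},\qquad \|u^x_{\ne}(t)\|_{L^2}+\|u_0^x(t)-U_\infty\|_{L^\infty}\le C\varepsilon T^{-1}.$$
2. **Scattering.** The functions $\omega_{\ne}(t,x+tU_\infty(y),y)$ converge in $L^2$ to a limit $f_\infty$.
3. **Depletion.** For $0<\ell\le1$,
$$\Big\|\frac{\omega_{\ne}(t)}{(y-y_*)^2+1/T}\Big\|_{L^2}\le C\varepsilon T^\delta,\qquad \|f_\infty\|_{L^2(|y-y_*|\le\ell)}\le C\varepsilon\ell^{2-2\delta}.$$

The solution coincides with any other solution with the same datum for which $u-(y^2/2,0)\in H^1$ and $\omega-y\in W^{1,\infty}$, locally uniformly in time. This follows from the usual $L^2$ estimate on the differences of the vorticities and of the mean velocities. We do not treat Gevrey data, walls, or several critical points.

**Method.** We replace the Gevrey multipliers of [BM] by analyticity along the scaling $(t,y)\mapsto(e^{-2\sigma}t,e^\sigma y)$. This combines the dilation analyticity of Aguilar–Combes with Klainerman's vector field method, which Wei–Zhang–Zhu applied to linear damping.

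After a Fourier transform in $y$, the linearized operator is a Schrödinger operator with a repulsive inverse-square tail, and depletion becomes a Rellich inequality. In a suitable negative norm, the nonlinearity loses one analytic derivative with an integrable coefficient. This controls the echoes and permits a Cauchy–Kovalevskaya iteration in the form of Nishida [N].

As in [BM], the coordinates follow the mean flow. Here they follow a delayed time average of it, which avoids a loss of derivatives.

## 2. Formulation

### 2.1 Coordinates

Write the physical position as $(x+X(t),Y(t,w))$, with $X(0)=\dot X(0)=0$ and $Y(0,w)=w$. A prime or $\partial$ denotes $\partial_w$. Put
$$J=Y',\quad j=1/J,\quad v=\partial_tY,\quad q=jv,\quad b=(jw)',$$
$$u=(\dot X+w^2/2+j\psi',\,-\partial_x\psi),\qquad \Omega=\Delta_J\psi:=(j\psi')'+J\partial_x^2\psi,\qquad Z=j\psi_0'.$$
Then $\omega=j(w+\Omega)$ and $\Omega_0=Z'$. Set
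$$\Gamma=\partial_w+tw\partial_x,\qquad P=\Gamma\psi,\qquad Q=\partial_x\psi,$$
$$\{f,g\}=f_xg'-f'g_x=f_x\Gamma g-g_x\Gamma f.$$
The time derivative at fixed $y$ is $\partial_t-q\partial_w$, and $\partial_tJ=(qJ)'$. The vorticity equation and the mean momentum equation therefore become
$$\partial_t\Omega_k+ikH\Omega_k=N_k\quad(k\ne0),\qquad H=w^2/2-b\Delta_J^{-1},\tag{1}$$
$$\partial_tZ=G_0+qw-\ddot X,\tag{2}$$
where
$$N=\{\psi,j\Omega\}+(q\Omega)'=\partial_x\{\psi,Q\}+G',\qquad G=j\{\psi,j\psi'\}+q\Omega.\tag{3}$$

We are free to choose $X$ and $v$. Fix $0\le\vartheta\in C_c^\infty(1/8,1/4)$ with integral one. Put $f^\flat(t)=\int\vartheta(s)f(st)\,ds$ and $\chi=(1-e^{-t})^{12}$. We impose
$$R=G_0+wv(j-1/J^\flat),\tag{4}$$
$$E=Z(0)+\int_0^tR,\qquad Z=E-\chi E^\flat,\qquad h=\partial_t(\chi E^\flat),\tag{5}$$
$$v=-J^\flat\,\frac{h-h|_{w=0}}{w},\qquad \ddot X=h|_{w=0}.\tag{6}$$
These give $\partial_tZ=R-h=G_0+qw-\ddot X$. So it suffices to solve (1) and (3)–(6).

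### 2.2 The complex parameter

For small $\sigma\in\mathbb C$ we solve this system with
$$J(0)=e^\sigma,\qquad \psi(0)=e^{-2\sigma}\psi_{\rm in}(x,e^\sigma w),$$
and with $\chi(t)$ replaced by $\chi(e^{-2\sigma}t)$. Time remains real. Put
$$A=w\partial_w,\qquad \mathcal D=2t\partial_t-A+\partial_\sigma.$$
A family is *covariant of weight $n$* if $f^{\sigma+s}(t,w)=e^{ns}f^\sigma(e^{-2s}t,e^sw)$ for small real $s$. It then satisfies $\mathcal Df=nf$.

The unknowns $J,v,\psi,\Omega,Z,N,R$ will be covariant of weights $1,-2,-2,-1,-2,-3,-4$. Formulas (3)–(6) preserve this property. So does solving (1), by uniqueness. Also, $\mathcal D$ commutes with $t(\partial_t+ikH)$. With $\mathcal A=A+2iktH$, a solution of $\partial_tf+ikHf=F$ satisfies
$$\mathcal Af=2tF-\mathcal Df+\partial_\sigma f.\tag{7}$$

### 2.3 Norms

We choose small constants in the order $\lambda_0,a,\kappa,\varepsilon$, with $a\ll\delta$. We write $T^{+}$ for $T^{Ca}$ with an absolute constant $C$, and $\|\cdot\|$ for the $L^2(\mathbb R_w)$ norm. Put
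$$\rho=(w^2+1/T)^{1/2},\quad \Xi=T\rho,\quad r=\kappa T^{-a}/\Xi,\quad p=1+\rho^{-2},\quad K=T^{1/4}.$$
The function $r$ decreases in time, and $|r'|\le\kappa$.

For $\gamma\in[1,2]$ let $\bar\lambda(t)=\lambda_0(1+\gamma T^{-a})$. We use radii $\lambda_0/4\le\lambda<\bar\lambda(t)$, and write $d=d(t)=\bar\lambda(t)-\lambda$. Uniformly in $\gamma$,
$$d(s)-d(t)\ge a\lambda_0(t-s)T^{-1-a}\quad(s\le t),\qquad \int_0^t\frac{ds}{(1+s)d(s)^2}\lesssim\frac{T^a}{d(t)}.\tag{8}$$

Our functions are continuous in $t$. They are holomorphic for $|\sigma|<\bar\lambda$ and for $\zeta=w+i\eta$ with $|\eta|<\bar\lambda r(t,w)$. Define
$$f_k^\sharp(w)=\sup_{|\eta|\le\lambda r(t,w)}e^{-2|k\eta|}|f_k(w+i\eta)|.$$
For a nonnegative quantity $\mathcal Q_k(t,\sigma,\lambda)$, put
$$[\mathcal Q]=\sup_{k,\ |\sigma|\le\lambda}\langle k\rangle^2e^{\lambda|k|}\mathcal Q_k.$$
We write $\mathcal Q\preceq g(t)$ if $[\mathcal Q]\lesssim g(t)/d$ for all admissible $(t,\lambda)$.

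Since $2|\eta|\le\lambda$, Hölder's inequality for $\sharp$-functions gives the corresponding product estimate in $[\cdot]$. By Cauchy's estimate, each of $k$, $\partial_\sigma$, $r\partial_w$ costs $C/(\lambda'-\lambda)$ in passing from radius $\lambda'$ to radius $\lambda$.

We call $(t,\lambda)$ *interior* if $d\gtrsim T^{-a}$. At interior points, any fixed number of factors $k,\partial_\sigma,\Xi^{-1}\partial_w$ costs $T^+$.

For $k\ne0$ put
$$\Lambda=(k^2-\partial^2)^{1/2},\qquad \|f\|_{H^s}=\|\Lambda^sf\|,\qquad |f|_L=\|(\Lambda^2+L^2)^{-1}f\|.$$
We write $\nabla=(k,\partial_w)$.

**States.** For $\mathbf u=(\psi,\Omega)$ let
$$\mathcal E(\mathbf u)=T^2\|Q^\sharp\|+T\|\rho^{-1}(\nabla Q,\psi')^\sharp\|+T\|(\nabla P)^\sharp\|+T^{19/18}\|P^\sharp\|+\langle k\rangle\|p\Omega^\sharp\|+\|p\rho(\Gamma\Omega)^\sharp\|,$$
and $\|\mathbf u\|=\sup d\,T^{-\delta}[\mathcal E(\mathbf u)]$. The zero mode of $\psi$ enters only through $\psi_0'$.

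**Sources.** Let $c=1/50$, $\Pi=\int_0^wR$, and $\|f\|_{-1}=\|(K^2-\partial^2)^{-1/2}f\|$. Using only the nonzero modes of $N$, put
$$\|(N,R)\|=\sup d\Big[T^{3+c}\big(|N|_K+\|R\|_{-1}\big)+T^{1+c}\|p(N,R')^\sharp\|+T^{12/5}\|\Pi^\sharp/\rho\|_\infty\Big].$$

**Coefficients.** We require $v(t)$ to be holomorphic on the larger range $\lambda<\bar\lambda(t/2)$. On that range, set
$$|v|=\sup\max_{i\le3}T^{19/8}\rho^{1+i}(\partial^iv)^\sharp.$$
Assume $|v|<\epsilon_*$, a small absolute constant. Integrating in $J=e^\sigma+\int_0^tv'$ gives, on the complex strips,
$$\sum_{i\le2}\rho^i|\partial^i(J-e^\sigma)|+\rho^{1/4}|J'|\lesssim|v|,\qquad |J-J^\flat|\lesssim|v|T^{-11/8}\rho^{-2}.\tag{9}$$

In ordinary Sobolev norms, $\|v'\|_{H^{9/8}}+\|wv''\|_{H^1}\lesssim|v|T^{-17/16}$. Hence $J-1$ and $j-1$ are small multipliers on $H^s$ for $|s|\le9/8$, and $b-1$ is a small multiplier for $|s|\le1$. This holds uniformly in $k$. Put
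$$H_0=w^2/2+\Lambda^{-2},\qquad B=H-H_0.$$
A Neumann series gives
$$\|\Delta_J^{-1}\|_{H^s\to H^{s+2}}\lesssim1\quad(-\tfrac{17}8\le s\le0),\qquad \|B\|_{H^s\to H^{s+2}}\lesssim\lambda_0+\epsilon_*\quad(-\tfrac{17}8\le s\le-1),\tag{10}$$
with absolute constants. Conjugation by slowly varying weights shows that $\Delta_J$ is also injective on polynomially weighted spaces. Finally, if $\Omega=\Delta_J\psi$, a direct computation gives
$$B\Omega=-wj'\psi+\Lambda^{-2}\big((j'\psi)'-k^2(j-J)\psi\big).\tag{11}$$

## 3. Estimates for one Fourier mode

We take $k>0$; negative $k$ is treated by conjugation. Put $\theta=kt$ and $\mathcal A_0=A+2i\theta H_0$. In the variable $\xi$ dual to $w$,
$$H_0=-\tfrac12\partial_\xi^2+(k^2+\xi^2)^{-1}.$$
Let $\mu(\xi)$ be a real multiplier and $g=\mu f$. Integration by parts gives
$$2\operatorname{Re}\langle H_0f,\mu^2f\rangle=\|wg\|^2+2\|\Lambda^{-1}g\|^2-\|\mu_\xi f\|^2.\tag{12}$$
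Since $[A,\mu]$ is a real multiplier, $\operatorname{Im}\langle Af,\mu^2f\rangle=\operatorname{Im}\langle Ag,g\rangle$. Thus
$$\|wg\|^2+2\|\Lambda^{-1}g\|^2\le\|\mu_\xi f\|^2+\theta^{-1}\big(\|\Lambda g\|\|wg\|+|\langle\mathcal A_0f,\mu^2f\rangle|\big).\tag{13}$$
For $f\in L^2$, the uses of (13) below are justified by truncating $\mu$ and using local elliptic regularity in $\xi$.

**Lemma 1.** Let $\tau>0$, $W=\Lambda^2+\tau^2H_0$ and $|f|_*=\|W^{-1}f\|$. Then
$$\|\Lambda^{-2}\phi\|+\|w\Lambda^{-1}\phi\|+\|w^2\phi\|\lesssim\|H_0\phi\|,\tag{14}$$
$$\|\Lambda^2\phi\|+\tau^2\|H_0\phi\|+\tau\|A\phi\|+\tau\|\phi\|\lesssim\|W\phi\|.\tag{15}$$
Moreover $|f|_*\lesssim\min(|f|_{\sqrt\tau},\tau^{-2}\|H_0^{-1}f\|)$, and $|e^{-isH_0}f|_*\lesssim|f|_*$ for $|s|\le\tau$.

*Proof.* For (14), take $\mu=\Lambda^{-1}$ in (12) and use $|\mu_\xi|\le\Lambda^{-2}$. For (15), expand $\|W\phi\|^2$ and apply (12) with $\mu=\Lambda$ to the cross term. The bounds on $|f|_*$ follow by duality. Since $[W,H_0]=-(2A+1)$, we have $\|[W,H_0]W^{-1}\|\lesssim1/\tau$. Gronwall's inequality and duality give the last assertion. ∎

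**Lemma 2.** Let $f\in L^2$, $L^2=\tau\le2\theta$, $m=L^2/(\Lambda^2+L^2)$ and $\nu\in\{0,1/8\}$. Then
$$\|\Lambda^{-2-\nu}f\|+\|\Lambda^{-1-\nu}m^2wf\|\lesssim L^{-\nu}|f|_L+\theta^{-1}\|\Lambda^{-\nu}m^2\mathcal Af\|,\tag{16}$$
$$|f|_L\lesssim|f|_*+(\tau/\theta)|\mathcal Af|_*+\tau|Bf|_*,\tag{17}$$
$$\tau|Bf|_*\lesssim(\tau/k^2)^{-1/4}\|\Lambda^{-2}f\|\qquad\text{if }\tau\ge k^2.\tag{18}$$
In particular, $\|\Lambda^{-2}f\|\lesssim|f|_L+(\tau/\theta)|\mathcal Af|_L$.

*Proof of (16).* Take $\mu=\Lambda^{-1-\nu}m^2$ in (13). Since $|\mu_\xi/\mu|^2\le\frac32\Lambda^{-2}+C\Lambda^2L^{-4}$,
$$\|wg\|+\|\Lambda^{-1}g\|\lesssim L^{-2}\|\Lambda g\|+\theta^{-1}\|\Lambda\mu\mathcal A_0f\|.$$
In the first term on the right, frequencies $\Lambda\ll L$ are absorbed on the left. The other frequencies contribute $O(L^{-\nu}|f|_L)$. This proves (16) with $\mathcal A_0$ in place of $\mathcal A$. The difference $2i\theta Bf$ is absorbed using (10).

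*Proof of (17).* Put $g=W^{-1}f$ and $n=|f|_*+(\tau/\theta)|\mathcal A_0f|_*$. We have
$$[W,\mathcal A_0]=-2\partial^2+\tau^2\big(-w^2+[\Lambda^{-2},A]\big)-2i\theta(2A+1),$$
where $[\Lambda^{-2},A]$ is a multiplier of size $O(\Lambda^{-2})$. Lemma 1 gives $\|W^{-1}[W,\mathcal A_0]\|\lesssim\theta/\tau$. Therefore $\|\mathcal A_0g\|\lesssim\theta n/\tau$.

Apply (13) to $g$ with $\mu=(\Lambda^2+\tau)^{-1/2}$. This gives $\|w\mu g\|\lesssim n/\tau$, and so $|Ag|_L\lesssim n/\tau$. Hence
$$|f|_L\le\|g\|+\tau^2|H_0g|_L\lesssim n+\tau^2\theta^{-1}\big(|\mathcal A_0g|_L+|Ag|_L\big)\lesssim n.$$

*Proof of (18).* Pair (11) with $\phi$, where $\|W\phi\|\le1$. By Lemma 1 and interpolation,
$$\|w\phi\|+\|\Lambda^{-1}\phi\|\lesssim\tau^{-3/2},\qquad \|(w\phi)'\|+\|\phi\|\lesssim\tau^{-1}.$$
Thus $\|w\phi\|_\infty+\|\partial\Lambda^{-2}\phi\|_\infty\lesssim\tau^{-5/4}$. Since $\|j'\|\lesssim1$, the pairing is $O(\tau^{-5/4}+k^2\tau^{-2})\|\Delta_J^{-1}f\|$. ∎

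**Lemma 3.** The propagator of $\partial_t+ikH(t)$ is bounded on $L^2$, uniformly in $k$, $\sigma$ and time.

*Proof.* We show that
$$\sup_{\operatorname{Im}z>0}\|\Lambda^{-1}(2H_0-z^2)^{-1}\Lambda^{-1}\|<\infty.\tag{19}$$
By scaling we may take $k=1$. For large $|z|$, (19) follows from a Neumann series, because the free kernel is $O(1/|z|)$ and $\langle\xi\rangle^{-1}\in L^2$.

Let $-\phi_{\xi\xi}+2V\phi-z^2\phi=f$, with $V=\langle\xi\rangle^{-2}$. On each half-line put $s=|\xi|$ and $g=\partial_s\phi-iz\phi$. The multiplier $s\bar g$, as in [BPST], gives
$$\int(\tfrac12+s\operatorname{Im}z)|g|^2+\int(V-2V^2+2sV\operatorname{Im}z)|\phi|^2=\operatorname{Re}\int sf\bar g.$$
Hence $\|g\|+\|\Lambda^{-1}\phi\|\lesssim\|\Lambda f\|+\|\Lambda^{-2}\phi\|$.

If (19) failed for bounded $z$, local compactness would give a nonzero homogeneous solution with $\operatorname{Im}z\ge0$ and $g,\Lambda^{-1}\phi\in L^2$. There are three cases.

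- If $\operatorname{Im}z>0$, then $\phi$ decays exponentially. This contradicts $H_0\ge0$.
- If $z=0$, integration by parts gives $\int(|\phi_\xi|^2+2V|\phi|^2)=0$.
- If $z\ne0$ is real, then $\phi\sim c_\pm e^{iz|\xi|}$ at $\pm\infty$, because $V\in L^1$. Constancy of $\operatorname{Im}(\bar\phi\phi_\xi)$ forces $c_\pm=0$, so $\phi=0$.

This proves (19).

By Kato's smoothing theorem [K], (19) implies that $f\mapsto\Lambda^{-1}e^{-i\theta H_0}f$ is bounded from $L^2$ to $L^2_\theta L^2$. It also implies that the retarded operator with kernel $\Lambda^{-1}e^{-i(\theta-\theta')H_0}\Lambda^{-1}$ is bounded on $L^2_\theta L^2$. By (10), $\Lambda B(t)\Lambda$ is uniformly small. The Duhamel series therefore converges uniformly. ∎

The next lemma controls the echoes. Its loss depends only on the ratio of the relative length of the time interval to the loss of radius.

**Lemma 4.** Let $t\ge2$, $\ell\le t/2$ and $\lambda<\lambda'<\bar\lambda(t/2)$. Let $\varphi$ be smooth and supported in $I=[t-\ell,t]$, with $|\partial_s^i\varphi|\lesssim_i\ell^{-i}$. Let $F$ be covariant and $L^2$-valued for $s\in\operatorname{supp}\varphi$ and $|\sigma|\le\lambda'$. If $\partial_sf+ikHf=\varphi F$ and $f(t-\ell)=0$, then
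$$\sup_{|\sigma|\le\lambda}|f(t)|_K\lesssim\mathfrak m^C\Phi,\qquad \mathfrak m=1+\frac{\ell}{t(\lambda'-\lambda)},\qquad \Phi=\ell\sup_{\operatorname{supp}\varphi,\ |\sigma|\le\lambda'}|F|_K.$$
Here $K=K(t)$ and $C$ is absolute.

*Proof.* The source $\varphi K^2(\Lambda^2+K^2)^{-1}F$ contributes $O(\Phi)$, by Lemma 3 and $|f|_K\le K^{-2}\|f\|$. It remains to bound $\|\Lambda^{-2}f\|$ for the source $F^{(0)}=\varphi\Lambda^2(\Lambda^2+K^2)^{-1}F$.

The function $f^{(i)}=(\ell\mathcal D/t)^if$ solves the equation with source $F^{(i)}=(\ell/t)^i(\mathcal D+2)^iF^{(0)}$. Covariance of $F$ gives $\ell\|\Lambda^{-2}F^{(i)}\|\lesssim_i\Phi$.

Put $L^2=\tau=k\ell$ and $\tilde\tau=\tau/k^2$. For $i\le60$, let $\mathcal X_i,\mathcal Y_i,\mathcal Z_i$ be the suprema of
$$\|\Lambda^{-2}f^{(i')}\|,\qquad |f^{(i')}|_L,\qquad |f^{(i')}|_*$$
over $i'\le i$, $s\in I$ and $|\sigma|\le\lambda+i(\lambda'-\lambda)/60$. Formula (7), Cauchy's estimate and Lemma 2 give
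$$\mathcal X_i\lesssim\Phi+\mathfrak m\mathcal Y_{i+1},\qquad \mathcal Y_i\lesssim\Phi+\mathfrak m\mathcal Z_{i+1}+\tau\sup|Bf^{(i')}|_*.\tag{20}$$
If $\tilde\tau\ge1$, Duhamel's formula for $H_0$ and (18) give $\mathcal Z_i\lesssim\Phi+\tilde\tau^{-1/4}\mathcal X_i$. Consequently
$$\mathcal X_i\lesssim\mathfrak m^2\big(\Phi+\tilde\tau^{-1/4}\mathcal X_{i+2}\big).\tag{21}$$

To end this recursion we prove a crude bound, valid for all $\tilde\tau$. Rescale so that $k=1$ and $\tau=\tilde\tau$, and put $V=H-w^2/2$. The operator $V^*$ maps $L^2$ to $H^2$. Its first two commutators with $w$ are bounded on $L^2$, because $[\Delta_J,w]=j\partial+\partial j$. Set
$$n_0(\phi)=\|\phi\|+\tau^2\|\langle w\rangle^2\phi\|,\qquad n(\phi)=\|\Lambda^2\phi\|+\tau^2\|\langle w\rangle^2\phi\|.$$
Then $\|W\phi\|\lesssim n(\phi)\lesssim(1+\tau)\|W\phi\|$ and $n(V^*\phi)\lesssim n_0(\phi)$.

Commute $w$ twice with the adjoint equation and use Lemma 3. This shows that $n_0$ grows by at most $C(1+\tau)^2$ in time $\tau$. Multiplication by $e^{isw^2/2}$ is bounded in the norm $n$ for $|s|\le\tau$. Treating $V^*\phi$ as a source, we find that $n$ grows by at most $C(1+\tau)^3$.

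By duality, in the norm $|\cdot|_*$ the propagator is $O((1+\tau)^4)$ and $B$ is $O(1+\tau)$. Now (20) and $\mathcal X_i\le(1+\tilde\tau)\mathcal Y_i$ give
$$\mathcal X_i\lesssim\mathfrak m(1+\tilde\tau)^7\Phi.$$
This suffices if $\tilde\tau\le1$. Otherwise apply it after 28 iterations of (21). ∎

**Lemma 5.** If $\Delta_Jf=g$ on the strip, then
$$(\nabla f)^\sharp\lesssim|\nabla f|+rg^\sharp,\qquad f^\sharp\lesssim|f|+r(\nabla f)^\sharp.$$
If positive weights satisfy $|(\varpi\varrho)'|\lesssim\varpi$, then
$$\|\varpi\varrho\nabla f\|\lesssim\|\varpi f\|+\|\varpi\varrho^2g\|.$$
In particular, for $\varpi\in\{1,\rho^{-2}\}$ and with a constant independent of $\kappa$,
$$\|\varpi f^\sharp\|\lesssim\|\varpi f\|+\|\varpi r^2g^\sharp\|.\tag{22}$$

*Proof.* Apply Gronwall's inequality to $(kf,jf')$ on vertical segments, using $|J|\le2$. For the weighted estimate, pair the equation with $\varpi^2\varrho^2f$. ∎

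## 4. The linear problem

**Proposition 6.** Given covariant $v,N,R$ with $|v|<\epsilon_*$, define $\mathbf u$ by (1), (5) and the data of §2.2. Then
$$\|\mathbf u\|\lesssim\varepsilon+\|(N,R)\|.$$

*Proof.* Normalize the right side to one. In Steps 1–4 we take $k\ne0$.

On the strip belonging to time $t$, the factor $e^{-iks\zeta^2/2}$ is bounded for $|s|\le t$. By (22), $\Delta_J^{-1}$ is bounded in the norm $\|f^\sharp\|$. Picard iteration therefore gives a holomorphic solution with $\|\Omega_k^\sharp\|<\infty$.

Let $M(t)$ be the least constant such that
$$[\|\psi^\sharp(s)\|]\le M(t)(1+s)^{\delta-2}/d(s)\qquad\text{for }s\le t.$$
Let $\delta_1=\alpha\delta/2$, where $\alpha\in(0,1)$ is the absolute constant of Step 3. Put $M_*=1$ for $t\le2$, and
$$M_*(t)=1+\sup_{s\le3t/4}(1+s)^{-\delta_1}M(s)\qquad\text{for }t>2.$$

**Step 1: decay at interior points.** By (14), the operators $H_0^{-1}w^2$, $H_0^{-1}\Lambda^{-2}$ and $H_0^{-1}\Lambda^{-2}\partial w$ are bounded. Use the identities
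$$1=\frac{w^2(w^2+2/T)}{\rho^4}+\frac1{T^2\rho^4}=\frac{w^2}{\rho^2}+\frac1{T\rho^2}.$$
They give
$$\|H_0^{-1}f\|\lesssim k^2\sum_{i\le2}\|\rho^{-2}\Xi^{-i}\partial^if\|,\qquad \|H_0^{-1}\Lambda^{-2}f'\|\lesssim\sum_{i\le1}\|\rho^{-1}\Xi^{-i}\partial^if\|.$$
By (9), $|j'|/\rho\lesssim T^{5/8}$. Using (11), we obtain at interior points
$$\big[\|H_0^{-1}N\|+|k|\|H_0^{-1}B\Omega\|\big]\lesssim T^+\big(T^{-1-c}+T^{\delta-11/8}M(t)\big).\tag{23}$$

Let $t>2$, $s\in[t/2,3t/4]$, and let $(s,\lambda)$ be interior. All earlier points with this $\lambda$ are interior too. Duhamel's formula for $H_0$ and (23) give $[\|H_0^{-1}\Omega(s)\|]\lesssim M_*(t)$.

Apply (17) and then (16), with $L^2=\tau=\theta=|k|s$ and $\nu=0$. By (7), $\mathcal A\Omega=2sN+\Omega+\partial_\sigma\Omega$. Using $|f|_*\lesssim\theta^{-2}\|H_0^{-1}f\|$ and two Cauchy estimates in $\sigma$, we get
$$[\|\Lambda^{-2}\Omega(s)\|+\|\psi(s)\|]\lesssim T^{-2}T^+M_*(t).\tag{24}$$

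**Step 2: estimates up to the boundary of the domain.** For $t>2$, choose a cutoff $\varphi_0$ equal to zero for $s\le t/2$ and to one for $s\ge3t/4$. The function $\varphi_0\Omega$ has source $\dot\varphi_0\Omega+\varphi_0N$. The first term is controlled by Lemma 4 and (24).

For the second, write $\varphi_0=\sum_{i\ge1}\varphi_i$ on $s<t$. Here $\varphi_i$ is supported where $\ell_i/4\le t-s\le\ell_i=2^{-i}t$. Put
$$d_i=d(t-\ell_i/4)\gtrsim d+\ell_iT^{-1-a}.$$
Apply Lemma 4 between the radii $\lambda+d_i/4$ and $\lambda+d_i/2$, so that $\mathfrak m\lesssim T^a$. Then take one factor $k$ or $\partial_\sigma$. The $i$th piece contributes at most $CT^+T^{-3}\ell_id_i^{-2}$.

Since $\sum\ell_id_i^{-2}\lesssim T^{1+a}/d$, formula (7) gives
$$|k||\Omega|_K+|\mathcal A\Omega|_K\preceq T^{-2}T^+M_*.\tag{25}$$
Now use (16) with $L^2=T$. We have $\Lambda^{-\nu}m^2(\Lambda^2+K^2)\lesssim T^{1-\nu/2}$, and therefore
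$$|k|\big(\|\Lambda^{-2-\nu}\Omega\|+\|\Lambda^{-1-\nu}m^2w\Omega\|\big)\preceq T^{-2-\nu/2}T^+M_*.\tag{26}$$
In particular $\|Q\|\preceq T^{-2}T^+M_*$. For $t\le2$ this last bound follows from Lemma 3 and (8).

**Step 3: the vorticity on complex strips.** With $g=N+ikb\psi$,
$$\Omega(t,\zeta)=e^{-ik(t-t_0)\zeta^2/2}\Omega(t_0,\zeta)+\int_{t_0}^te^{-ik(t-s)\zeta^2/2}g(s,\zeta)\,ds.\tag{27}$$
We use (27) twice: with weight $\varpi=1$ and $t_0=0$, and, if $t>2$, with $\varpi=\rho(t)^{-2}$ and $t_0=t/2$. Throughout $[t_0,t]$ we keep the strip of the final time $t$.

Consider the initial term when $t_0=t/2$. Then $r(t)\le0.82\,r(t_0)$. Work on rectangles of size comparable to $\lambda r(t_0,w)$. By the two-constants theorem and local interpolation, the supremum of $|\psi(t_0)|$ over 90% of the height is at most $C\mathsf A^\alpha\mathsf B^{1-\alpha}$, with an absolute $\alpha\in(0,1)$. Here $\mathsf A$ is the local $L^2$ average of $\psi$ on the real axis. The quantity $\mathsf B$ is the local $L^2$ average of its supremum over the full height.

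Cauchy's estimate bounds $\rho^{-2}|\Omega|$ by $Ck^2T^2T^+$ times this supremum. Square and sum over rectangles, using Hölder's inequality. For small $\kappa$, the factor $e^{2|k|\lambda r}$ is absorbed by the interior margin. At interior $(t_0,\lambda)$, (24) gives
$$[\|\rho^{-2}\Omega^\sharp(t_0)\|]\lesssim T^+M_*^\alpha(T^{\delta+\delta_1}M_*)^{1-\alpha}\le T^+T^{\delta-\delta_1}M_*.$$

Next, by (22),
$$\|\varpi g^\sharp\|\lesssim\|\varpi N^\sharp\|+\|\varpi Q\|+\kappa^2|k|T^{-1-2a}\|\varpi\Omega^\sharp\|.$$
The exponential in (27) is at most $\exp(C\kappa|k|(t-s)T^{-1-a})$. Apply Gronwall's inequality for each $k$. By (8), for small $\kappa$ the total growth factor from time $s$ is at most $e^{|k|d(s)/4}$.

Estimate the remaining sources at radius $\lambda+d(s)/2$. After including one factor $k$, the resulting integral is controlled by (8). Together with (22), this gives
$$|k|\|p\Omega^\sharp\|+T^2\|Q^\sharp\|\preceq T^+T^{\delta-\delta_1}M_*.\tag{28}$$

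Choose $a$ so small that $T^+\le T^{\delta_1}$ in all these estimates. Then $M(t)\le CM_*(t)$. Since $M_*(t)$ involves only times up to $3t/4$, $M$ is finite by induction. The factor $(1+s)^{-\delta_1}$ then shows that $M$ is bounded. Hence $M_*\lesssim1$.

We now know that $\|pg^\sharp\|\preceq T^{\delta-\delta_1-1}T^+$. Apply $\partial_\sigma$ and $r\partial_w$ to (27), using Cauchy's estimate on $g$ and (8) again. Combine the result with
$$\zeta\Gamma\Omega=2tg+\Omega+\partial_\sigma\Omega,\qquad \rho|\Gamma\Omega|\lesssim|\zeta\Gamma\Omega|+\Xi^{-1}|\Omega'|+|k\Omega|.\tag{29}$$
This yields $\|p\rho(\Gamma\Omega)^\sharp\|\preceq T^\delta$. Lemma 5 with $\varrho=1/\Xi$ also yields $\|\rho^{-1}(\nabla Q)^\sharp\|\preceq T^{\delta-1}$.

**Step 4: the derivative $P$.** Commuting $\Gamma$ with $\Delta_J$ gives
$$\Delta_JP=\Gamma\Omega-(j'\psi')'+k^2J'\psi+ikt(j\partial+\partial j)\psi.\tag{30}$$
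By (9) and Step 3, we have $\|\rho^{-1}(\Delta_JP)^\sharp\|\preceq T^\delta$. Also, the last three terms of (30) have $H^{-1}$ norm $\preceq T^{\delta-1}$. For $t\le2$ this suffices, by (10) and Lemma 5.

For $t>2$, put $\Theta=\Lambda^2+T$ and $f=\Gamma\Omega$. Inserting $1=w^2/\rho^2+1/(T\rho^2)$ in $\langle\Theta^{-1}f,f\rangle$ gives
$$\|\Theta^{-1/2}f\|^2\lesssim\big(\|\Theta^{-1}wf\|+T^{-1}\|\Theta^{-1/2}f\|\big)\|f/\rho\|.$$
Since $wf=\mathcal A\Omega+2tbQ$, estimate (25) implies $\|\Theta^{-1/2}f\|\preceq T^{\delta-1}$.

Take $m=T/\Theta$. We have $\Lambda^{-1-\nu}(1-m^2)\lesssim T^{-\nu/2}\Theta^{-1/2}$, and (26) controls $m^2f$. Hence
$$\|\Gamma\Omega\|_{H^{-1-\nu}}\preceq T^{\delta-1-\nu/2}.$$
The case $\nu=0$ and (30) give $\|P\|_{H^1}\preceq T^{\delta-1}$.

Now let $\nu=1/8$. Interpolation between $L^2$ and $H^{-2}$ gives $\|\Omega\|_{H^{-1-\nu}}\preceq T^{\delta-1-\nu}$. Use $P=\psi'+iktw\psi$ and
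$$\Delta_J(iktw\psi)=\Gamma\Omega-\Omega'+ikt(j\partial+\partial j)\psi.$$
By (10) and (26), $\|P\|_{H^{-\nu}}\preceq T^{\delta-1-\nu/2}$. Interpolating with $H^1$ gives $\|P\|\preceq T^{\delta-19/18}$. Lemma 5 extends both bounds on $P$ to the strip.

**Step 5: the zero mode.** By (5),
$$Z=(1-\chi)Z(0)+\int_0^t\mathcal K(t,s)R(s)\,ds,\qquad \mathcal K=1-\chi\int_{s/t}^\infty\vartheta.$$
The functions $\mathcal K$ and $t\partial_t\mathcal K$ are bounded, and they are $O(e^{-t/2})$ for $s\le t/8$. Covariance gives $AZ=2t\partial_tZ+\partial_\sigma Z+2Z$. Cauchy's estimate under the integral and (8) give
$$\|(Z,AZ)\|_{-1}\preceq T^{-2},\qquad \|p(Z',AZ')^\sharp\|+\|pr(Z'')^\sharp\|\preceq1.$$
The inequality in (29) then gives $\|p\rho(Z'')^\sharp\|\preceq T^\delta$. As in Step 4,
$$\|Z'\|^2\lesssim\|AZ\|_{-1}\big(\|Z''/\rho\|+\|Z'/\rho^2\|+T\|Z'\|\big)+T^{-1}\|Z'\|\|Z'/\rho^2\|.$$
Thus $\|Z'\|\preceq T^{\delta-1}$, and interpolation gives $\|Z\|\preceq T^{\delta-3/2}$. Integration on vertical segments extends both bounds to the strip. Since $P_0=\psi_0'=JZ$ and $Q_0=0$, the proof is complete. ∎

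## 5. The nonlinear terms and the coordinates

Let $\mathcal N(\mathbf u,v)=(N,R)$ be given by (3) and (4), where $\Omega=\Delta_J\psi$.

**Proposition 7.** Suppose two pairs $(\mathbf u,v)$ and $(\tilde{\mathbf u},\tilde v)$ both satisfy
$$[\mathcal E(\mathbf u)]\le\varepsilon_1T^{\delta+a},\qquad |v|\le\varepsilon_1\le\epsilon_*/2.$$
Then
$$\|\mathcal N(\mathbf u,v)-\mathcal N(\tilde{\mathbf u},\tilde v)\|\lesssim\varepsilon_1\big(\|\mathbf u-\tilde{\mathbf u}\|+|v-\tilde v|\big).$$

*Proof.* We give multilinear bounds, normalizing $[\mathcal E]$ to one for each factor $\mathbf u$. Every explicit factor $q$ or $v$ supplies a factor $|v|$.

Note that $P^\sharp/\rho\lesssim(\psi')^\sharp/\rho+tQ^\sharp$. The one-dimensional Sobolev inequality on the curves $w+i\lambda'r(t,w)$, $|\lambda'|\le\lambda$, gives
$$P^\sharp\lesssim\min(T^{-37/36},T^{-1}\rho^{1/2}),\qquad Q^\sharp\lesssim T^{-3/2}\rho^{1/2}.$$
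The first form of $N$ is
$$N=Q\Gamma(j\Omega)-jP\partial_x\Omega+q'\Omega+q\Gamma\Omega-twq\,\partial_x\Omega.$$
Here $Q^\sharp/\rho\lesssim T^{-5/4}$ and $|q'|+|q|/\rho+t|wq|\lesssim T^{-11/8}$. Therefore $\|pN^\sharp\|\lesssim T^{-37/36}$.

For the divergence form, we compute
$$\{\psi,Q\}=2Q\partial_xP-\partial_x(PQ),\qquad G=G_a'+G_b+v\partial_xQ,$$
where
$$G_a=-j^2PQ+qj\psi',\qquad G_b=2j^2QP'-tj^2Q^2+jj'Q(\psi'+2P)-q'j\psi'.$$
We have $\|\rho q^\sharp\|_\infty\lesssim T^{-19/8}$ and $\|\rho(q')^\sharp\|\lesssim T^{-17/8}$. Hölder's inequality and (9) give
$$\|PQ\|+\|G_a\|+\|vQ\|\lesssim T^{-3-1/36},\qquad \|Q\partial_xP\|_{L^1}+\|G_b^\sharp\|_{L^1}\lesssim T^{-3}.$$
Also $\|(K^2-\partial^2)^{-1/2}\|_{L^1\to L^2}\lesssim K^{-1/2}=T^{-1/8}$. Thus
$$|N|_K+\|G_0\|_{-1}\lesssim T^{-3-1/36}.$$

Since $\psi_0'=P_0$, the zero mode of $G_a$ is $O(T^{-5/2}\rho)$ on the strip. Integrate $G_b$ along the real axis and then along a segment of slope $\pm1$. This gives $|\int_0^\zeta G_0|\lesssim T^{-5/2}\rho$.

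The remaining term of (4) is $D=wv(j-1/J^\flat)$. By (9) and its analogue for $(J-J^\flat)'$,
$$|D|+\rho|D'|\lesssim|v|^2T^{-15/4}\rho^{-2}.$$
Hence $\|D^\sharp\|_{L^1}\lesssim|v|^2T^{-13/4}$ and $\|p(D')^\sharp\|\lesssim|v|^2T^{-3/2}$. Recall that $R'=N_0+D'$.

Every estimate beats the requirement of the source norm by at least $T^{-(1/36-c)}$, and $2\delta+2a<1/36-c$. Every term is at least quadratic in $(\mathbf u,v)$, polynomial in $\mathbf u$, and holomorphic in $v$. Taking differences in these formulas proves the proposition. ∎

**Proposition 8.** Given covariant $R$ and $v$ with $|v|<\epsilon_*$, define $v^{\rm new}$ by the right side of (6). Then $|v^{\rm new}|\lesssim\varepsilon+\|(0,R)\|$.

*Proof.* Only times $s\le t/4$ are used, while we need $\lambda<\bar\lambda(t/2)$. So a margin $d_0\gtrsim tT^{-1-a}$ is available.

Suppose $f$ is covariant and $f^\sharp\le\rho^\beta$ on $[t/8,t/4]$, at radius $\lambda+d_0/2$. We claim that
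$$(\partial^if^\flat)^\sharp\lesssim_i(T^a/d_0)^i\rho^{\beta-i}.$$
For $|w|\le T^{-1/2}$, this is Cauchy's estimate in $\zeta$. For $|w|\ge T^{-1/2}$, write $\zeta^i\partial^i$ as a polynomial in $A$. Covariance replaces $A$ by $2t\partial_t+\partial_\sigma$ plus a constant, and $t\partial_t$ falls on $\vartheta$. This proves the claim, for any smooth averaging kernel with the same support.

Apply the claim to $J$, $\Pi$ and $\int_0^t\Pi$. We have
$$h=\dot\chi E^\flat+\chi\,\partial_w\!\int s\vartheta(s)\Pi(st)\,ds.$$
The vanishing of $\chi$ at zero absorbs the negative powers of $t$, and $\dot\chi$ decays exponentially. Hence
$$(\partial^ih)^\sharp\lesssim(\varepsilon+\|(0,R)\|)(t/T)^3T^{-12/5}T^+\rho^{-i}\qquad(i\le4),$$
$$(\partial^iJ^\flat)^\sharp\lesssim(T/t)^iT^+\rho^{-i}\qquad(i\le3).$$
For $|w|\le T^{-1/2}$, write $(h(\zeta)-h(0))/\zeta=\int_0^1h'(s\zeta)\,ds$. Elsewhere divide directly. Since $12/5>19/8$, the result follows. ∎

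The maps in Propositions 6 and 8 are affine in $(N,R)$ and holomorphic in $v$. By Cauchy's estimate on complex lines, they are Lipschitz in $v$ on $|v|\le\epsilon_*/2$, with constant $O(\varepsilon+\|(N,R)\|)$.

## 6. Proof of the theorem

**Construction.** Let a subscript $n$ refer to the domain with $\gamma=1+2^{-n}$. Start with $(N^0,R^0)=0$, $v^{-1}=0$ and $\mathbf u^{-1}=0$. At stage $n$:

- define $v^n$ from $(R^n,v^{n-1})$ by Proposition 8;
- define $\mathbf u^n$ from $(N^n,R^n,v^n)$ by Proposition 6;
- put $(N^{n+1},R^{n+1})=\mathcal N(\mathbf u^n,v^n)$.

Let $e_n=\|\mathbf u^n-\mathbf u^{n-1}\|_n+|v^n-v^{n-1}|_n$. Then $e_0\lesssim\varepsilon$. On domain $n+1$ we have $d_i\gtrsim2^{-i}T^{-a}$ for $i\le n$. So on that domain
$$[\mathcal E(\mathbf u^n)]\lesssim T^{\delta+a}\sum_{i\le n}2^ie_i.$$
As long as this sum is $O(\varepsilon)$, Propositions 6–8 give $e_{n+1}\le C\varepsilon e_n$, with $C$ independent of $n$. For small $\varepsilon$ the induction closes.

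The iterates converge on the domain $\gamma=1$ to a solution of (1) and (3)–(6), with
$$\|\mathbf u\|+|v|\lesssim\varepsilon,\qquad \|(N,R)\|\lesssim\varepsilon^2.$$
At $\sigma=0$ the iterates are real and $J=1+O(\varepsilon)$. We therefore obtain a global classical Euler solution.

**Damping.** Repeat Step 1 of Proposition 6 with fixed radii below $\lambda_0$. The right side of (23) is now $O(\varepsilon T^{-1-c/2})$. The two Cauchy estimates in $\sigma$ cost only constants. Hence $[\|\psi_{\ne}\|]\lesssim\varepsilon T^{-2}$, with no loss.

The profile $F_k=e^{iktw^2/2}\Omega_k$ satisfies
$$\partial_tF_k=e^{iktw^2/2}(N_k+ikb\psi_k),\tag{31}$$
whose right side is integrable in time with values in $L^2$. So $F_{\ne}$ is $O(\varepsilon)$ in $L^2$ and converges to a limit $F_\infty$. Interpolation and (10) give $\|\psi_{\ne}'\|_{L^2}\lesssim\varepsilon/T$. This proves the bounds on $u^y$ and $u_{\ne}^x$.

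**The limiting shear.** The bound on $v$ shows that $Y$, $J$ and $b$ converge uniformly, and
$$|Y-Y_\infty|\lesssim\varepsilon T^{-11/8}/\rho.$$
Also $\ddot X=O(\varepsilon T^{-19/8})$. So $\dot X$ converges to some $c_\infty$, and $X-c_\infty t$ converges. Define
$$U_\infty(Y_\infty(w))=c_\infty+w^2/2,\qquad y_*=Y_\infty(0).$$
Then $U_\infty''\circ Y_\infty=j_\infty b_\infty=1+O(\varepsilon)$.

If $Y(t,w)=Y_\infty(\tilde w)$, then $|w^2-\tilde w^2|\lesssim\varepsilon T^{-11/8}$. Together with $\|Z\|_\infty\lesssim\varepsilon T^{\delta-37/36}$, this proves the bound on $u_0^x-U_\infty$.

**Scattering.** For $k\ne0$ and $y=Y(t,w)$,
$$e^{iktU_\infty(y)}\omega_k(t,y)=jF_k(t,w)\exp\big(ik(tU_\infty(y)-X-tw^2/2)\big).$$
The real function $tU_\infty(y)-X-tw^2/2$ converges uniformly. Since $F_{\ne}$ converges in $L^2$ and the changes of variable converge in $C^1$, assertion 2 follows.

**Depletion.** We have $\rho^2\approx(y-y_*)^2+1/T$. The first bound in assertion 3 is therefore contained in $\|\mathbf u\|\lesssim\varepsilon$.

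At $t=\ell^{-2}$, it gives $\|F_{\ne}(t)\|_{L^2(|w|\le2\ell)}\lesssim\varepsilon\ell^{2-2\delta}$. By (31), the subsequent change of $F_{\ne}$ on this set is at most
$$C\varepsilon\int_{\ell^{-2}}^\infty\big(\ell^2s^{-1-c}+s^{-2}\big)\,ds\lesssim\varepsilon\ell^2.$$
This proves the second bound and completes the proof. ∎
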